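\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Periodic Points on Symplectic Four-Manifolds]{Periodic Points of Strongly Non-degenerate Hamiltonian Diffeomorphisms of Closed Symplectic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Hamiltonian diffeomorphisms of an arbitrary closed symplectic four-manifold whose iterates are all non-degenerate. For these maps we prove the Hofer--Zehnder conjecture, and we prove the Conley conjecture whenever the manifold is not rational. More precisely, if such a map has finitely many periodic points, then the manifold is $S^2\times S^2$, $\bC P^2$ or a blow-up of $\bC P^2$, every periodic point is fixed, and the number of these points is the Euler characteristic. Nothing is assumed about the symplectic class or the quantum homology.
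\end{abstract}

\maketitle

\section{Introduction}

A theorem of Franks \cite{Fr1,Fr2} says that a Hamiltonian diffeomorphism of the two-sphere has either two or infinitely many periodic points. On a closed surface of positive genus there are always infinitely many, by Franks and Handel \cite{FH}. Each of these facts is the model for a long-standing problem in higher dimensions.

The first problem is the conjecture of Hofer and Zehnder \cite[p.~263]{HZ}: a Hamiltonian diffeomorphism of a closed symplectic manifold with more fixed points than the Arnold conjecture requires should have infinitely many periodic points. Shelukhin \cite{Sh1} proved this, with a homological count of fixed points, on monotone manifolds whose even quantum homology is semisimple. \c{C}ineli, Ginzburg and G\"urel \cite{CGG3} gave another proof of a version for strongly non-degenerate maps. Atallah and Lou \cite{AL} replaced monotonicity by semipositivity, and Bai and Xu \cite{BX1} treated toric manifolds. In all of these works some form of semisimplicity supplies a uniform bound on the finite bars of Floer homology.

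The second problem is to decide where the Conley conjecture holds, that is, on which manifolds every Hamiltonian diffeomorphism has infinitely many periodic points. After the work of Salamon and Zehnder \cite{SaZ}, Hingston \cite{Hi}, Ginzburg \cite{Gi}, Hein \cite{He} and others, Ginzburg and G\"urel \cite{GG2} showed that it holds unless some $A\in\pi_2(M)$ has $\omega(A)>0$ and $c_1(A)>0$. Chance and McDuff conjectured that its failure forces holomorphic spheres; see \cite{GG1}. Recently Bai, Shelukhin, Wilkins and Xu \cite{BSWX}, extending \cite{CGG2,Sh2}, proved that a manifold is geometrically uniruled if it carries a pseudo-rotation, a map all of whose iterates have the minimal number of fixed points. To pass from finitely many periodic points to the minimal number, one needs the Hofer--Zehnder conjecture.

These results leave both problems open in dimension four, even for maps with non-degenerate iterates. For instance, they cover neither $S^2\times\Sigma_g$ with $g\ge1$, nor the blow-up of a K3 surface, nor the monotone cubic surface. In this paper we solve both problems for such maps in dimension four, the second one up to diffeomorphism of the manifold.

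\subsection*{Main Results}

Let $(M,\omega)$ be a closed connected symplectic manifold and let $\phi=\phi^1_H$ be the time-one map of $H\in C^\infty(S^1\times M)$. A point $x$ is a \emph{contractible $k$-periodic point} if $\phi^k(x)=x$ and the loop $t\mapsto\phi^{kt}_H(x)$ is contractible. It is a \emph{contractible periodic point} if this holds for some $k\ge1$, and a \emph{contractible fixed point} if it holds for $k=1$. The map $\phi$ is \emph{strongly non-degenerate} if $1$ is not an eigenvalue of $d\phi^k(x)$ for any $k\ge1$ and any fixed point $x$ of $\phi^k$.

\begin{thm}\label{theo1}
Let $\phi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a closed connected symplectic four-manifold $M$. If $\phi$ has finitely many contractible periodic points, then all of them are contractible fixed points, and their number is $\dim H_*(M;\bQ)$.
\end{thm}

Thus a strongly non-degenerate map with more than $\dim H_*(M;\bQ)$ contractible fixed points has periodic points of arbitrarily large minimal period. This is the Hofer--Zehnder conjecture for such maps. Together with \cite{BSWX} and McDuff's theorem on immersed spheres \cite{Mc}, it also determines the manifold.

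\begin{thm}\label{theo2}
Let $\phi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a closed connected symplectic four-manifold $M$. Then one of the following holds.
\begin{itemize}
\item The map $\phi$ has infinitely many periodic points.
\item The manifold $M$ is diffeomorphic to $S^2\times S^2$ or to $\bC P^2\#s\overline{\bC P}{}^2$ for some $s\ge0$, and $\phi$ has exactly $\chi(M)$ periodic points, all of them fixed.
\end{itemize}
\end{thm}

The list is sharp. Each manifold on it carries a toric symplectic form, and a topological generator of the torus is strongly non-degenerate with exactly $\chi(M)$ periodic points. Not every symplectic form on these manifolds occurs. The monotone cubic surface has no pseudo-rotation by Seidel and Wilkins \cite{SW}, so the first alternative always holds there.

Unlike the theorems of \cite{Sh1,AL,BX1,GG2}, our results do not allow degenerate periodic points. We use the non-degeneracy of all iterates and make no claim without it.

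Our starting point is the method of Li \cite{Li} for Hamiltonian diffeomorphisms of $\bR^{2n}$ that are linear at infinity, which develops arguments of G\"urel \cite{Gu} and Masci \cite{Ma}. Two iterates $k>l$ with $k-l\ll l$ are joined by a homotopy of size $O(k-l)$, while the gaps in the action spectrum have size proportional to $l$. Floer homology in a window therefore cannot change between the two iterates. The indices do change, and this is a contradiction.

On a closed manifold the action spectrum may be dense, and recapping may absorb the change of index. We replace the action gap by the least energy $b_k$ occurring in the Floer differential of $\phi^k$. We replace the index by the exponent $D_k(x)$ of the equivariant parameter in the pants product of Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ}; this exponent does not depend on the capping. It was used to study pseudo-rotations in \cite{CGG2,Sh2,BSWX}, and the growth of $b_k$ along powers of a prime is an idea of \cite{Sh1,CGG3}.

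The proof has three steps. First, the largest non-zero minors of the equivariant differential give an inequality between the exponents at the sources and at the targets of the Floer differential. Second, the zero-energy products of \cite{CGG1} show that certain elliptic points are neither sources nor targets. In dimension four this turns the inequality into an equality whenever all rotation angles of $\phi^k$ are close to zero, and then the equivariant complex splits. Third, we carry the splitting from $\phi^k$ to $\phi^{k+1}$, where the exponents have moved, and obtain a power series with a pole.

\subsection*{Structure of the Paper}

Section \ref{sec:prel} fixes notation, computes the exponents and states the Floer theory that we use. Section \ref{sec:bases} constructs bases of the Floer complexes and proves the splitting. Section \ref{sec:proofs} compares two consecutive iterates and proves Theorems \ref{theo1} and \ref{theo2}. Appendix \ref{app} contains two algebraic lemmas.

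\section{Preliminaries}\label{sec:prel}

\subsection{Conventions and notation}

From now on $\dim M=4$. The Hamiltonian $H^{\times k}(t,z)=kH(kt,z)$ generates $\phi^k$, and $H^-(t,z)=-H(-t,z)$ generates $\phi^{-1}$. For every contractible fixed point $x$ we fix a disc bounded by its orbit. We write $i_H(x,k)$ for the Conley--Zehnder index of the $k$-fold orbit with the $k$-fold disc. The index is normalized to equal $2$ at a non-degenerate maximum of a $C^2$-small autonomous Hamiltonian. With respect to the degree $2-i_H$, the Floer differential has degree $1$ and the pair-of-pants product has degree $0$.

For $t\in\bR$ let $\{t\}=t-\lfloor t\rfloor$, and let $\|t\|$ be the distance from $t$ to $\bZ$. If $A$ is a matrix, $A_{I,J}$ is the submatrix with rows in $I$ and columns in $J$.

For an odd prime $p$ put $e=(p-1)/2$ and
\[
\Lambda=\Big\{\sum_{i\ge0}a_iT^{\lambda_i}\ :\ a_i\in\bF_p,\ 0\le\lambda_i\to\infty\Big\},\qquad R=\Lambda[[u]].
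\]
The ring $\Lambda$ is a valuation ring and $R$ is a local domain. Discarding all positive powers of $T$ gives homomorphisms $\Lambda\to\bF_p$ and $R\to\bF_p[[u]]$. We call them \emph{reduction} and write $g\mapsto\overline g$, also for vectors and matrices. An element of $R$ is a unit exactly when its reduction is a unit.

Let $\cO$ be obtained from $R$ by inverting every element with non-zero reduction. It is a local ring, and reduction extends to the map onto its residue field $\bF_p((u))$. By Lemma \ref{le:ring},
\begin{equation}\label{eq:ring}
R\cap T^\lambda\cO=T^\lambda R\qquad(\lambda\ge0).
\end{equation}
In particular, if $g\in R\cap T^\lambda\cO$, then the reduction of $T^{-\lambda}g$ contains no negative power of $u$.

\subsection{Iteration of the index}\label{sec:index}

Let $\phi$ be strongly non-degenerate and let $x$ be a contractible fixed point. The normal forms of symplectic matrices give the iteration formula \cite[Section 8.3]{Lo}
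\begin{equation}\label{eq:iter}
i_H(x,k)=k\,n_x+\sum_{j=1}^{\nu_x}\big(2\lfloor k\alpha_{x,j}\rfloor+1\big),\qquad k\ge1.
\end{equation}
Here $n_x\in\bZ$, $\nu_x\in\{0,1,2\}$, and the numbers $\exp(\pm2\pi i\alpha_{x,j})$ are eigenvalues of $d\phi(x)$. We fix such an expression for every $x$ and call the $\alpha_{x,j}$ the \emph{angles}. They are irrational.

Until the end of Section \ref{sec:compare} we make the following assumption.

\begin{itemize}
\item[\textbf{(A)}] The map $\phi$ is strongly non-degenerate, and the set $X$ of its contractible periodic points is finite. Every $x\in X$ is a contractible fixed point and $n_x$ is even. The odd prime $p$ satisfies $\|\alpha\|>2/p$ for every angle $\alpha$.
\end{itemize}

Put $r=\#X$. The parity of $i_H(x,k)$ is that of $\nu_x$ for all $k$. Accordingly we call $x$ \emph{odd} if $\nu_x=1$ and \emph{even} otherwise. We call $x$ \emph{definite} if $\nu_x=2$ and for every $\eta>0$ there is a non-zero integer $K$, of either sign, with
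\begin{equation}\label{eq:definite}
\{K\alpha_{x,1}\}<\eta,\qquad \{K\alpha_{x,2}\}<\eta .
\end{equation}
Fix $\eta_0\in(0,1/p)$ so small that \eqref{eq:definite} with $\eta=\eta_0$ has no solution $K\ne0$ whenever $\nu_x=2$ and $x$ is not definite. An integer $k\ge1$ is a \emph{return time} if $\|k\alpha\|<\eta_0$ for every angle $\alpha$.

Passing from $H$ to $H^-$ changes the signs of all $n_x$ and all angles. Hence it preserves (A), the parities, the definite points and the return times.

Define the \emph{exponent} $D_k(x)$ by
\[
2D_k(x)=p\big(2-i_H(x,k)\big)-\big(2-i_H(x,pk)\big).
\]
By \eqref{eq:iter},
\begin{equation}\label{eq:D}
D_k(x)=(2-\nu_x)e+\sum_{j=1}^{\nu_x}\big\lfloor p\{k\alpha_{x,j}\}\big\rfloor .
\end{equation}

\begin{lemma}\label{le:index}
Let $x\in X$ and $k,l\ge1$.
\begin{enumerate}
\item If $x$ is odd, then $e\le D_k(x)\le 3e$.
\item If $k$ is a return time and $x$ is odd, then $D_{k+1}(x)>e$.
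\item If $k$ is a return time and $x$ is even and not definite, then $D_k(x)=2e$.
\item If $\nu_x=2$ and $\{k\alpha_{x,j}\}+\{l\alpha_{x,j}\}<1$ for $j=1,2$, then
\begin{equation}\label{eq:indexzero}
i_H(x,k+l)=i_H(x,k)+i_H(x,l)-2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:D}, and part (4) from \eqref{eq:iter}. In (2) we have $\|(k+1)\alpha_{x,1}\|>2/p-\eta_0>1/p$, so the last term of \eqref{eq:D} is positive.

Part (3) is clear if $\nu_x=0$. If $\nu_x=2$, each $\{k\alpha_{x,j}\}$ lies in $(0,\eta_0)$ or in $(1-\eta_0,1)$. They cannot lie in the same interval, since $K=k$ or $K=-k$ would then solve \eqref{eq:definite} with $\eta=\eta_0$. Hence $D_k(x)=0+(p-1)$.
\end{proof}

\subsection{Floer homology}

Every symplectic four-manifold is semipositive, so Floer theory is available over $\bF_p$ \cite{HS,PSS,MS}. We use only contractible orbits.

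\subsubsection{The Floer complex}

Let $(C_k,d_k)$ be the Floer complex of $H^{\times k}$ over $\Lambda$. It is the free $\Lambda$-module with basis $X$, graded by parity, and $d_k$ counts a rigid trajectory of energy $\lambda$ with weight $\pm T^\lambda$. Over the fraction field of $\Lambda$ its homology is that of $M$, so
\begin{equation}\label{eq:rank}
r=\dim H_*(M;\bF_p)+2\operatorname{rank}d_k .
\end{equation}
A change of auxiliary data changes $C_k$ by an isomorphism whose reduction is the identity. The complex of $(H^-)^{\times k}$ is dual to $C_k$, with $X$ as the dual basis.

Let $b_k\in(0,\infty]$ be the least valuation of an entry of $d_k$. It is the same for $H$ and $H^-$.

\subsubsection{Homotopies between nearby iterates}

Put $c=2\max|H|+2$. The following is the analogue on a closed manifold of the $O(k-l)$ estimate in \cite{Li}.

\begin{prop}\label{pr:cont}
For $k\ne l$ there are even chain maps $f\colon C_l\to C_k$ and $g\colon C_k\to C_l$ such that $fg$ is chain homotopic over $\Lambda$ to $T^{c|k-l|}\,\mathrm{id}$.
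\end{prop}

\begin{proof}
Say $k>l$; the other case is the same. Let $\wedge$ denote concatenation in time. Then $H^{\times l}$ is a reparametrization of $0\wedge H^{\times l}$, and $H^{\times k}$ is a reparametrization of $H^{\times(k-l)}\wedge H^{\times l}$. Reparametrizations are realized by flat Hamiltonian connections over the cylinder. The linear homotopy $H^s$ between the two concatenations satisfies
\[
\iint\max_M|\partial_sH^s_t|\,ds\,dt\le(k-l)\max|H|.
\]
So the two iterates are joined by a connection with this bound on its total curvature. Count a solution along which the action drops by $\lambda$ with weight $\pm T^{\lambda+c(k-l)/2}$. The exponent is positive by the energy identity. This defines $f$ and $g$. Along the usual deformation of the composite connection to the constant one, the total curvature is at most $2(k-l)\max|H|$. Hence the chain homotopy is also defined over $\Lambda$.
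\end{proof}

\subsubsection{The pair-of-pants product}

\begin{prop}[\cite{PSS,CGG1}]\label{pr:prod}
For $k,l\ge1$ there is a $\Lambda$-linear chain map $*\colon C_k\otimes C_l\to C_{k+l}$ with the following properties. If $x,y\in X$ are distinct, then $\overline{y*x}=0$. If \eqref{eq:indexzero} holds, then $\overline{x*x}=\pm x$.
\end{prop}

The product is defined by pulling $H_t\,dt$ back to a branched cover of the cylinder, and its reduction counts the solutions of zero energy. Such a solution covers the orbit of a single point $x$. Its linearized operator is injective, so it is regular when its index vanishes; see \cite{CGG1,Se}. The vanishing of the index is \eqref{eq:indexzero}.

\subsubsection{Equivariant Floer homology}

Let $(W,d)$ be a complex with an action of $\bZ/p$ generated by $\tau$, and let $\mathsf N=1+\tau+\dots+\tau^{p-1}$. Put $B(W)=W[[u]]\oplus\theta W[[u]]$, where $\deg u=2$ and $\deg\theta=1$, with differential
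\begin{equation}\label{eq:B}
\delta w=dw+\theta(1-\tau)w,\qquad \delta(\theta w)=-\theta\,dw+u\mathsf Nw .
\end{equation}
We apply this to $C_k^{\otimes p}$, with the tensor product taken over $\Lambda$ and with $\tau$ the signed cyclic permutation. Since $p$ is odd, $\tau a^{\otimes p}=a^{\otimes p}$ for every homogeneous $a$. Thus $a^{\otimes p}$ and $\theta a^{\otimes p}$ are cycles whenever $a$ is a homogeneous cycle.

For $J\subset X$ let $\hat J=\{\theta^\epsilon x: x\in J,\ \epsilon=0,1\}$. The next statement describes the equivariant Floer complex of $\phi^{pk}$ and the equivariant pants product. They were introduced in \cite{Se,SZ}. For monotone manifolds see \cite{Sh1}, for semipositive ones \cite{Su,AL}, and for all closed symplectic manifolds \cite{BX2,BSWX}.

\begin{prop}\label{pr:equiv}
For $k\ge1$ there is a free $R$-module $E_k$ with basis $\hat X$, an odd $R$-linear differential $\delta_k$ on it, and an even $R$-linear chain map $\cP_k\colon B(C_k^{\otimes p})\to E_k$, with the following properties.
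\begin{enumerate}
\item Setting $u=\theta=0$ defines a chain map from $E_k$ onto $C_{pk}$.
\item The reduction of $\cP_k(\theta^\epsilon x_1\otimes\dots\otimes x_p)$ vanishes unless $x_1=\dots=x_p$, and
\[
\overline{\cP_k(\theta^\epsilon x^{\otimes p})}=\gamma_{k,x,\epsilon}\,u^{D_k(x)}\theta^\epsilon x,\qquad \gamma_{k,x,\epsilon}\in\bF_p^\times .
\]
\end{enumerate}
\end{prop}

In (2) the power of $u$ is dictated by the degree, and $\gamma_{k,x,\epsilon}\ne0$ is the local isomorphism theorem of \cite{SZ}. Since $\theta^\epsilon x^{\otimes p}$ is a cycle after reduction, (2) implies $\overline{\delta_k}=0$.

We also need the action of the class $\theta$ and the compatibility with continuation maps. Both are standard in equivariant Floer theory (compare \cite{SW,Wi}). We give the argument because we need the homotopies to be defined over $R$.

\begin{lemma}\label{le:natural}
There are odd $R$-linear maps $\vartheta\colon E_k\to E_k$ and even $R$-linear chain maps $F\colon E_{k+1}\to E_k$ with the following properties, where $\simeq$ denotes chain homotopy over $R$.
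\begin{enumerate}
\item $\vartheta\delta_k=-\delta_k\vartheta$ and $\vartheta^2\simeq0$. For $x\in X$ we have $\overline{\vartheta x}\in\bF_p^\times\,\theta x$.
\item $F\vartheta\simeq\vartheta F$ and $F\cP_{k+1}\simeq\cP_kf^{\otimes p}$, where $f\colon C_{k+1}\to C_k$ is the map of Proposition \ref{pr:cont}.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivariant operations count pairs formed by a gradient line in $S^\infty$ and a solution of a Floer equation on a surface with an action of $\bZ/p$.

Pull the connection defining $f$ back to the connected unbranched $p$-fold cover of the cylinder. The equivariant count, with weight $\pm T^{\lambda+pc/2}$ for an action drop $\lambda$, defines $F$. Next pull the same connection back to the cyclic $p$-fold cover with $p$ inputs and one output that is branched at $(s_0,0)$, and let $s_0$ run through $\bR$. At the two ends of this family the surface breaks into the configurations defining $F\cP_{k+1}$ and $\cP_kf^{\otimes p}$. For every $s_0$ the total curvature is at most $p\max|H|<pc/2$. So the resulting homotopy is defined over $R$.

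There are $p$ critical points of each index in $S^\infty$. Thus each pair carries a label $j\in\bZ/p$, the difference between the positions of the two ends of the gradient line in their $\bZ/p$-orbits. Labels are locally constant on moduli spaces and add under breaking. Hence all the identities above, and those of Proposition \ref{pr:equiv} stating that $\delta_k^2=0$ and that $\cP_k$ is a chain map, remain true if each pair is given the extra weight $(1+t)^j\in\bF_p[t]/(t^3)$. In \eqref{eq:B} this replaces $\tau$ by $(1+t)\tau$.

Write the twisted differential of $E_k$ as $\delta_k+t\vartheta+t^2\kappa$. Its square is zero, so
\[
\delta_k\vartheta+\vartheta\delta_k=0,\qquad \vartheta^2=-\delta_k\kappa-\kappa\delta_k .
\]
The terms of first order in $t$ in the chain map equations show that $F$ and $\cP_k$ commute with $\vartheta$ up to homotopy. On $B(C_k^{\otimes p})$ we have $\vartheta(x^{\otimes p})=-\theta x^{\otimes p}$. The last claim of (1) now follows from Proposition \ref{pr:equiv}(2) and $\overline{\delta_k}=0$.
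\end{proof}

\section{Construction and Properties of the Bases}\label{sec:bases}

Fix $k\ge1$ and put $m=\operatorname{rank}d_k$. The module $Z=\ker d_k$ is a direct summand of $C_k$. Apply the Smith normal form over the valuation ring $\Lambda$ to $d_k\colon C_k/Z\to Z$ in each parity (compare \cite{UZ}). We get a homogeneous basis
\[
a_1,\dots,a_m,\quad a'_1,\dots,a'_m,\quad z_1,\dots,z_{r-2m}
\]
of $C_k$ with
\[
d_ka_i=T^{\beta_i}a'_i,\qquad d_ka'_i=d_kz_j=0,\qquad \beta_i\ge b_k>0 .
\]
Put $\beta=\beta_1+\dots+\beta_m$.

Let $G$ be the matrix whose columns are these vectors in the basis $X$. Let $G'$ consist of the columns $a'_i$, and let $G''$ consist of the rows $a_i^*$ of $G^{-1}$ dual to the $a_i$. Choose $m$-element sets $I,J\subset X$ such that the rows $I$ of $\overline{G'}$ are independent and the columns $J$ of $\overline{G''}$ are independent. We think of $J$ as the set of sources of the differential and of $I$ as the set of targets. Since $Z=\ker G''$,
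\begin{equation}\label{eq:splitC}
C_k=Z\oplus\Lambda^J .
\end{equation}
Let $m_1$ be the number of odd vectors among the $a_i$. As the basis is homogeneous, $J$ has exactly $m_1$ odd points and $I$ has exactly $m_1$ even points.

\begin{lemma}\label{le:minor}
The entries of $\delta_k$ are divisible by $T^{pb_k}$ in $R$. Its minors of size $2m$ lie in $T^{2p\beta}R$. The reduction of $T^{-2p\beta}\det(\delta_k)_{\hat I,\hat J}$ is $\gamma u^{2N}$ with $\gamma\in\bF_p^\times$ and
\begin{equation}\label{eq:N}
N=\sum_{x\in I}D_k(x)-\sum_{x\in J}D_k(x)-me .
\end{equation}
In particular $N\ge0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{le:tate} and map its two-dimensional complex to $C_k$ by $a\mapsto a_i$, $a'\mapsto T^{\beta_i}a'_i$. For $\epsilon=0,1$ we obtain $\xi_i^\epsilon\in B(C_k^{\otimes p})\otimes_R\cO$ with
\[
\xi^\epsilon_i\equiv\theta^\epsilon a_i^{\otimes p}\pmod{T^{\beta_i}},\qquad
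\delta\xi_i^\epsilon=\gamma_{i,\epsilon}\,u^{-e}\,T^{p\beta_i}\,\theta^\epsilon (a_i')^{\otimes p},
\]
where $\gamma_{i,\epsilon}\in\bF_p^\times$. Let $\Sigma$ be the $2r\times2r$ matrix over $\cO$ whose columns are
\[
\cP_k(\xi_i^\epsilon),\qquad \cP_k\big(\theta^\epsilon (a_i')^{\otimes p}\big),\qquad \cP_k\big(\theta^\epsilon z_j^{\otimes p}\big).
\]
The columns of the second and third kind are cycles.

If $v\in C_k$ is homogeneous and $\overline v=\sum v_xx$, then $v_x^p=v_x$, and Proposition \ref{pr:equiv}(2) gives
\[
\overline{\cP_k(\theta^\epsilon v^{\otimes p})}=\sum_{x\in X}v_x\,\gamma_{k,x,\epsilon}\,u^{D_k(x)}\theta^\epsilon x .
\]
Therefore
\begin{equation}\label{eq:Sigma}
\overline\Sigma=\operatorname{diag}\big(\gamma_{k,x,\epsilon}u^{D_k(x)}\big)\cdot(\overline G\oplus\overline G),
\end{equation}
and $\Sigma$ is invertible over the local ring $\cO$.

Let $\Sigma'$ consist of the $2m$ columns of the second kind, and let $\Sigma''$ consist of the $2m$ rows of $\Sigma^{-1}$ dual to the columns of the first kind. Since $\cP_k$ is a chain map,
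\begin{equation}\label{eq:factor}
\delta_k=\Sigma'\cdot\operatorname{diag}\big(\gamma_{i,\epsilon}u^{-e}T^{p\beta_i}\big)\cdot\Sigma'' .
\end{equation}
Thus $\delta_k$ has rank $2m$, its entries are divisible by $T^{pb_k}$ in $\cO$, and its minors of size $2m$ lie in $T^{2p\beta}\cO$. All of these elements belong to $R$, so the first two claims follow from \eqref{eq:ring}.

The minor with rows $\hat I$ and columns $\hat J$ is a product of three determinants. By \eqref{eq:Sigma} and the choice of $I$ and $J$, the outer two reduce to non-zero constants times
\[
u^{2\sum_{x\in I}D_k(x)}\qquad\text{and}\qquad u^{-2\sum_{x\in J}D_k(x)} .
\]
The middle one is a non-zero constant times $u^{-2me}T^{2p\beta}$. This gives the stated reduction. It lies in $\bF_p[[u]]$, so $N\ge0$.
\end{proof}

The next lemma finds iterates with prescribed angles for which $b_k$ is large.

\begin{lemma}\label{le:gap}
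\begin{enumerate}
\item For all $k,l\ge1$ we have $b_{pk}\ge pb_k$ and $b_l\ge b_k-c|k-l|$.
\item For any $k_0\in\bZ$, $\eta>0$ and $L>0$ there is $k\ge1$ such that $b_k>L$ and $\|(k-k_0)\alpha\|<\eta$ for every angle $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{le:minor} and Proposition \ref{pr:equiv}(1).

For the second, put $\lambda=c|k-l|$ and assume $b_k>\lambda>0$. Proposition \ref{pr:cont} gives
\[
fg=T^\lambda+d_kh+hd_k=T^\lambda U,\qquad \overline U=\mathrm{id}.
\]
Both $f$ and $g$ are $r\times r$ matrices. So $g$ is invertible over the fraction field, with inverse $T^{-\lambda}U^{-1}f$. Hence $d_l=T^{-\lambda}g\,d_k\,U^{-1}f$, and $b_l\ge b_k-\lambda$.

For (2), recall that the returns of a translation of a torus to a neighborhood of $0$ have bounded gaps. So there is $l_0$ such that every interval $[p^j,p^j+l_0]$ contains an integer $k$ satisfying the condition on the angles. By (1), $b_k\ge p^jb_1-cl_0$, which exceeds $L$ for large $j$.
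\end{proof}

\begin{lemma}\label{le:definite}
For every $k\ge1$, neither $I$ nor $J$ contains a definite point.
\end{lemma}

\begin{proof}
Let $x$ be definite. We claim that if $d_ka=T^\lambda a'$ with homogeneous $a,a'\in C_k$, then the coefficient of $x$ in $\overline{a'}$ is zero.

By definiteness there is an integer $k_0$ with $0<\{k_0\alpha_{x,j}\}<1-\{k\alpha_{x,j}\}$ for $j=1,2$. By Lemma \ref{le:gap}(2) there is $K\ge1$ that satisfies the same inequalities and has $b_K>\lambda+ck$. Then also $b_{K+k}>\lambda$. Regard $x$ as an element of $C_K$. We have
\[
T^\lambda(a'*x)=(d_ka)*x=d_{k+K}(a*x)\pm a*(d_Kx).
\]
The right side is divisible by a power of $T$ greater than $\lambda$, so $\overline{a'*x}=0$. By Lemma \ref{le:index}(4) and Proposition \ref{pr:prod}, $\overline{a'*x}$ equals $\pm x$ times the coefficient of $x$ in $\overline{a'}$. This proves the claim.

Hence the row $x$ of $\overline{G'}$ vanishes, and $x\notin I$. In the dual complex, the differential of $(a'_i)^*$ is $\pm T^{\beta_i}a_i^*$. The point $x$ is also definite for $H^-$, so the claim for $H^-$ shows that the column $x$ of $\overline{G''}$ vanishes. Thus $x\notin J$.
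\end{proof}

We can now lift the splitting \eqref{eq:splitC} to the equivariant complex.

\begin{lemma}\label{le:split}
Let $k$ be a return time. Then $D_k(x)=e$ for every odd $x\in J$, and
\[
E_k=\ker\delta_k\oplus R^{\hat J}.
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{le:definite} and \ref{le:index}(3), $D_k=2e$ at the $m_1$ even points of $I$ and at the $m-m_1$ even points of $J$. So \eqref{eq:N} becomes
\[
N=\sum_{x\in I\text{ odd}}\big(D_k(x)-3e\big)+\sum_{x\in J\text{ odd}}\big(e-D_k(x)\big).
\]
No term is positive, by Lemma \ref{le:index}(1). Since $N\ge0$, every term vanishes. This proves the first claim and shows that $N=0$.

By Lemma \ref{le:minor}, $\det(\delta_k)_{\hat I,\hat J}$ is therefore $T^{2p\beta}$ times a unit of $R$, and it divides every minor of size $2m$. By Cramer's rule, the matrix
\[
\big((\delta_k)_{\hat I,\hat J}\big)^{-1}(\delta_k)_{\hat I,\hat X}
\]
has entries in $R$. It defines a map $E_k\to R^{\hat J}$ that is the identity on $R^{\hat J}$. As $\delta_k$ has rank $2m$, the rows in $\hat I$ span its row space over the fraction field of $R$. So the kernel of this map is $\ker\delta_k$.
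\end{proof}

\begin{rmk}
This is the step that needs dimension four. In higher dimensions the exponent of a non-definite point at a return time can take several values in each parity, and $N\ge0$ no longer forces $N=0$.
\end{rmk}

\section{The proofs of the Theorems}\label{sec:proofs}

\subsection{The comparison of two consecutive iterates}\label{sec:compare}

Put $L=pcr+1$. By Lemma \ref{le:gap}(2) we can fix a return time $k$ with $b_k\ge L+c$. Then $b_{k+1}\ge L$.

For $j=k,k+1$, both $d_j$ and $\delta_j$ vanish modulo $T^L$, the latter by Lemma \ref{le:minor}. Hence $\vartheta^2=0$ and $F\vartheta=\vartheta F$ modulo $T^L$. By Lemma \ref{le:natural}(1), the elements $x$ and $\vartheta x$ with $x\in X$ form a basis of $E_j$. So
\[
V_j=E_j/(T^LE_j+\vartheta E_j)
\]
is a free module over $R/T^L$ with basis $X$, graded by parity. The map $F$ induces an even map $F\colon V_{k+1}\to V_k$.

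Let $Y\subset X$ be the set of odd points. It is a basis of the odd parts $C_j^{\rm odd}$ and $V_j^{\rm odd}$. Define
\[
S_j\colon C_j^{\rm odd}\to V_j^{\rm odd},\qquad S_j(a)=[\cP_j(a^{\otimes p})].
\]

\begin{lemma}\label{le:S}
The map $S_j$ is additive, and $S_j(\mu a)=\mu^pS_j(a)$ for $\mu\in\Lambda$. Moreover $F\circ S_{k+1}=S_k\circ f$.
\end{lemma}

\begin{proof}
The rule for scalars is clear. The mixed terms of $(a+a')^{\otimes p}$ form free orbits of $\bZ/p$, so their sum is $\mathsf Nw$ for some $w$. By \eqref{eq:B}, $u\mathsf Nw\equiv\delta(\theta w)$ modulo $T^L$. Thus
\[
u\,\cP_j(\mathsf Nw)\equiv\delta_j\cP_j(\theta w)\equiv0\pmod{T^L}.
\]
Since $u$ is not a zero divisor in $R/T^L$, additivity follows. The last identity follows from Lemma \ref{le:natural}(2), because $a^{\otimes p}$ is a cycle and $\delta_k$ vanishes modulo $T^L$.
\end{proof}

We also write $S_j$ for the $Y\times Y$ matrix with columns $S_j(x)$. By Proposition \ref{pr:equiv}(2),
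\begin{equation}\label{eq:Sbar}
\overline{S_j}=\operatorname{diag}\big(\gamma_{j,x,0}\,u^{D_j(x)}\big)_{x\in Y}.
\end{equation}
For a matrix $A$ over $\Lambda$, let $A^{(p)}$ be the matrix of the $p$-th powers of its entries. The minors of $A^{(p)}$ are the $p$-th powers of the minors of $A$.

\begin{lemma}\label{le:odd}
The differential $d_k$ vanishes on $C_k^{\rm odd}$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:bases} for this $k$. Suppose that $m_1>0$, and let $J_1=J\cap Y$, a set with $m_1$ elements.

\medskip\noindent\emph{Step 1: A quotient for the $k$-th iterate.}
The map $\vartheta$ preserves $\ker\delta_k$, so it acts on $Q=E_k/\ker\delta_k$. By Lemma \ref{le:split}, $Q$ is free with basis $\hat J$. By Lemma \ref{le:natural}(1), the elements $x$ and $\vartheta x$ with $x\in J$ form another basis. Hence $Q/(T^LQ+\vartheta Q)$ is free over $R/T^L$ with basis $J$. It is a quotient of $V_k$, and on the odd parts we get a linear map
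\[
\rho\colon V_k^{\rm odd}\to(R/T^L)^{J_1},\qquad \rho(x)=x\quad(x\in J_1).
\]

If $z\in Z$ is odd, then $\cP_k(z^{\otimes p})\in\ker\delta_k$, so $\rho S_k(z)=0$. Let $\pi\colon C_k^{\rm odd}\to\Lambda^{J_1}$ be the projection given by \eqref{eq:splitC}. Let $P$ be the $J_1\times J_1$ matrix with columns $\rho S_k(x)$, $x\in J_1$. By Lemma \ref{le:S} we have the matrix identity
\begin{equation}\label{eq:stepone}
\rho\,S_k=P\,\pi^{(p)}.
\end{equation}
By \eqref{eq:Sbar} and Lemma \ref{le:split}, $\overline P$ is diagonal with entries in $\bF_p^\times u^e$.

\medskip\noindent\emph{Step 2: Passing to the next iterate.}
Put $A=\pi f\colon C_{k+1}^{\rm odd}\to\Lambda^{J_1}$ and $\rho'=\rho F$. By Lemma \ref{le:S} and \eqref{eq:stepone},
\begin{equation}\label{eq:steptwo}
\rho'\,S_{k+1}=P\,A^{(p)}\qquad\text{over }R/T^L .
\end{equation}
As in the proof of Lemma \ref{le:gap}, $fg=T^cU$ with $\overline U=\mathrm{id}$. So the restriction of $Ag$ to $\Lambda^{J_1}$ has a determinant of valuation $cm_1$. Let $\lambda$ be the least valuation of a minor of $A$ of size $m_1$, attained at the columns $Y_0\subset Y$. The Cauchy--Binet formula gives $\lambda\le cm_1$. Hence $p\lambda\le pcr<L$.

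\medskip\noindent\emph{Step 3: The pole.}
Lift the matrices $\rho'$, $P$ and $S_{k+1}$ to $R$. By \eqref{eq:Sbar}, $S_{k+1}$ is invertible over $\cO$. From \eqref{eq:steptwo} and the Cauchy--Binet formula,
\[
\det\rho'_{J_1,Y_0}\equiv\det P\sum_{Y'\subset Y,\ \#Y'=m_1}\big(\det A_{J_1,Y'}\big)^p\,\det\big(S_{k+1}^{-1}\big)_{Y',Y_0}\pmod{T^L\cO}.
\]
Thus $\det\rho'_{J_1,Y_0}\in R\cap T^{p\lambda}\cO$. Divide by $T^{p\lambda}$ and reduce. Since $\overline{S_{k+1}}$ is diagonal, only the term $Y'=Y_0$ survives, and we obtain
\[
\overline{T^{-p\lambda}\det\rho'_{J_1,Y_0}}=\gamma\prod_{x\in Y_0}u^{\,e-D_{k+1}(x)},\qquad\gamma\in\bF_p^\times .
\]
By Lemma \ref{le:index}(2), this is a negative power of $u$. This contradicts \eqref{eq:ring}. Therefore $m_1=0$.
\end{proof}

\subsection{The proof of Theorem \ref{theo1}}

Let $X$ be the finite set of contractible periodic points of $\phi$, and let $r=\#X$. Choose $q\ge1$ such that every $x\in X$ is a contractible $q$-periodic point. The set of contractible periodic points of $\phi^{2q}$ is again $X$. Passing from $H^{\times q}$ to $H^{\times 2q}$ doubles the integers $n_x$ and the angles in \eqref{eq:iter}. So $H^{\times2q}$ satisfies (A) for every sufficiently large prime $p$. We take $p$ so large that also
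\[
\dim H_*(M;\bF_p)=\dim H_*(M;\bQ).
\]

Choose $k$ for this Hamiltonian as in Section \ref{sec:compare}. By Lemma \ref{le:odd}, $d_k$ vanishes on the odd part. The conditions on $k$ are the same for the inverse Hamiltonian. So the dual of $d_k$ also vanishes on the odd part, which means that $d_k$ vanishes on the even part. Hence $d_k=0$, and \eqref{eq:rank} gives $r=\dim H_*(M;\bQ)$.

Finally, the Floer complex of $H$ itself computes the homology of $M$. So $\phi$ has at least $r$ contractible fixed points. They lie in $X$, and therefore they exhaust $X$. \qed

\subsection{The proof of Theorem \ref{theo2}}

We use two known results.

\begin{prop}[{\cite[Theorem 1.2]{BSWX}}]\label{pr:BSWX}
Let $\phi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a closed symplectic manifold $(M,\omega)$ with finitely many periodic points. Suppose that, for some prime $p$, every $\phi^{p^j}$ has exactly $\dim H_*(M;\bF_p)$ contractible fixed points. Then for every compatible almost complex structure there is a non-constant holomorphic sphere through every point of $M$.
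\end{prop}

\begin{prop}[{\cite{Mc}; see \cite[Chapter 7]{We}}]\label{pr:Mc}
Suppose that a closed connected symplectic four-manifold contains, for some compatible almost complex structure, a simple Fredholm regular holomorphic sphere with Chern number at least $2$. Then it is $\bC P^2$, or an $S^2$-bundle over a closed oriented surface blown up at $s\ge0$ points.
\end{prop}

Suppose that $\phi$ has finitely many periodic points. By Theorem \ref{theo1}, Proposition \ref{pr:BSWX} applies for large $p$. Choose a compatible almost complex structure for which all simple spheres are regular. The simple spheres in a class $A$ with one marked point form a manifold of dimension $2c_1(A)$ \cite{MS}. So the simple spheres with $c_1\le1$ cover a set of measure zero in $M$. Every non-constant sphere has the same image as a simple one. Hence there is a simple sphere with $c_1\ge2$, and Proposition \ref{pr:Mc} applies.

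Suppose that $M$ is an $S^2$-bundle over a surface of genus $g\ge1$, blown up at $s$ points. Then $\dim H_*(M;\bQ)=4+4g+s$. A connected double cover of the base induces a double cover $\widetilde M\to M$. It is an $S^2$-bundle over a surface of genus $2g-1$, blown up at $2s$ points, so
\[
\dim H_*(\widetilde M;\bQ)=8g+2s .
\]
The pull-back of $H$ generates a strongly non-degenerate Hamiltonian diffeomorphism of $\widetilde M$. Its contractible periodic points are exactly the preimages of those of $\phi$. Applying Theorem \ref{theo1} to both maps gives $8g+2s=2(4+4g+s)$, which is false.

So $M$ is $\bC P^2$ or the base is a sphere. In either case $M$ is diffeomorphic to $S^2\times S^2$ or to a connected sum of $\bC P^2$ with copies of $\overline{\bC P}{}^2$. Then $M$ is simply connected, so every periodic point is contractible, and $\dim H_*(M;\bQ)=\chi(M)$. Theorem \ref{theo1} gives the remaining assertions. \qed

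\appendix
\section{Two algebraic lemmas}\label{app}

\begin{lemma}\label{le:ring}
If $g\in R$ and $\overline g\ne0$, then $g$ is not a zero divisor in $R/T^\lambda$ for any $\lambda>0$. Consequently \eqref{eq:ring} holds.
\end{lemma}

\begin{proof}
Let $n$ be the order of vanishing of $\overline g$ at $u=0$. The first $n$ coefficients of $g$ have positive valuation. So $g=u^ng_0+T^\eta g_1$, where $g_0$ is a unit, $g_1\in R$ and $\eta>0$. If $j\eta\ge\lambda$, then $(u^ng_0)^j=(g-T^\eta g_1)^j$ is a multiple of $g$ in $R/T^\lambda$. Thus $g$ divides a power of $u$, and $u$ is not a zero divisor in $R/T^\lambda=(\Lambda/T^\lambda)[[u]]$.

If $h\in R\cap T^\lambda\cO$, then $gh\in T^\lambda R$ for some $g$ with $\overline g\ne0$. Hence $h\in T^\lambda R$.
\end{proof}

The second lemma is the computation behind the quasi-Frobenius map used in \cite{SZ,Sh1}. We need the exact power of $u$.

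\begin{lemma}\label{le:tate}
Let $C$ be the $\bZ$-graded complex over $\bF_p$ with basis $a,a'$ and $da=a'$. For $\epsilon=0,1$ there is $\xi^\epsilon\in B(C^{\otimes p})[u^{-1}]$ such that every tensor occurring in $\xi^\epsilon-\theta^\epsilon a^{\otimes p}$ has a factor $a'$, and
\[
\delta\xi^\epsilon=\gamma_\epsilon\,u^{-e}\theta^\epsilon (a')^{\otimes p},\qquad\gamma_\epsilon\in\bF_p^\times .
\]
\end{lemma}

\begin{proof}
The complex $\hat B=B(C^{\otimes p})[u^{-1}]$ is finite-dimensional in each degree, and we work degree by degree. It is acyclic because $C^{\otimes p}$ is. Let $\hat B_i$ be the subcomplex spanned by the tensors with at least $i$ factors $a'$.

For $0<i<p$, the tensors with exactly $i$ factors $a'$ span a free $\bF_p[\bZ/p]$-module, so $\hat B_i/\hat B_{i+1}$ is acyclic. The complexes $\hat B/\hat B_1$ and $\hat B_p$ have zero differential and are one-dimensional in each degree. Hence $\hat B/\hat B_p\to\hat B/\hat B_1$ is a quasi-isomorphism, and $\theta^\epsilon a^{\otimes p}$ lifts to a homogeneous $\xi^\epsilon\in\hat B$ with $\delta\xi^\epsilon\in\hat B_p$.

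Since $\hat B$ is acyclic, the connecting map from the homology of $\hat B/\hat B_p$ to $\hat B_p$ is injective. So $\delta\xi^\epsilon\ne0$. Its degree is $p\deg a+\epsilon+1$, and in this degree $\hat B_p$ is spanned by $u^{-e}\theta^\epsilon(a')^{\otimes p}$.
\end{proof}

\end{document}
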